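# Brezin–Gross–Witten description of the first-order phase transition in lattice gauge theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Wilson's lattice gauge theory with group $U(N)$ or $SU(N)$ has a first-order phase transition in every dimension $d\ge d_0$, where $d_0$ does not depend on $N$. The free energy and the transition point are given by the Brezin–Gross–Witten model, with errors that vanish as $d\to\infty$ uniformly in $N$. In the limit $N,d\to\infty$ we find the latent heat and the master field of both phases. The system jumps over the third-order Gross–Witten point. The proof uses a positive log-gas representation of the generalized Brezin–Gross–Witten integral and an infrared bound for the plaquette.

## 1 Introduction

For $G=U(N)$, the one-link integral
$$Z_G(J)=\int_G dU\,e^{N\operatorname{Re}\operatorname{Tr}J^\dagger U}\tag{1.1}$$
is known as the Brezin–Gross–Witten (BGW) model. It is what remains of lattice gauge theory when all links but one are frozen, and it was solved at large $N$ [BG, GW] in order to find the phases of that theory. Later it was studied as a KdV tau-function, together with its deformation, the generalized BGW model [MMS, A]. The enumerative interpretation sought in [A] is now known [N, CGG, AN]. Here we return to the question for which the model was introduced.

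Wilson's theory [W] with a closed subgroup $G\subset U(N)$ has a variable $U_l\in G$ on each link of $\mathbb Z^d$. Its weight is
$$\exp\Big(\beta\sum_p\operatorname{Re}\operatorname{Tr}U_p\Big),\qquad \beta=\frac{bN}{2(d-1)},\tag{1.2}$$
where $U_p$ is the product around the plaquette $p$. Fixed $b$ is the 't Hooft scaling.

For $d=2$, Gross and Witten found a third-order transition at $N=\infty$, and they suggested that it persists for $d=4$. Mean-field theory predicts a first-order transition instead, already at finite $N$ [W, BDI, GL, DZ]. Simulations show one for $SU(2)$ in five dimensions [Cr] and for $SU(N)$, $N\ge5$, in four (see [SSR]).

Strong coupling is rigorously understood [OS, Ch, SZZ]. Transitions have been proved for $U(1)$ [Gu, FS], for Potts gauge models [KS], at positive physical temperature [BS], and for actions with a specially designed narrow minimum [vES]. We know of no proof of a first-order transition for the action (1.2) with group $U(N)$ or $SU(N)$, in any dimension.

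We prove that this transition takes place for all $d\ge d_0$ and all $N$, with an absolute constant $d_0$ (Theorem 3.5). The average plaquette jumps by at least an absolute constant, so the transition survives the 't Hooft limit. It occurs at
$$b_t=4\min_{0<s<1}\frac{S(s)}{s^4}+O(d^{-1/23}),$$
where $S$ is the Legendre transform of $N^{-2}\log Z_G(\gamma\cdot1)$. The error is uniform in $N$. Any other compact group without invariant vectors also has a first-order transition, for $d\ge d_0(G)$.

If $N$ and $d$ tend to infinity in any manner, then
$$b_t\to\frac1{2s_*^3(1-s_*)}=6.42\ldots,\qquad \text{jump of the plaquette}\to s_*^4=0.625\ldots,$$
where $s_*=0.889\ldots$ is the root in $(3/4,1)$ of
$$\frac{s}{1-s}=2-4\log(2-2s).\tag{1.3}$$
In this limit the Wilson loops are those of freely independent Gross–Witten links (Theorem 3.7). The coupling $\gamma$ of these links jumps from $0$ to $4.51\ldots$, past the third-order point $\gamma=1$.

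The formulas are those predicted by mean-field theory. The strategy, to show that an interval of values is forbidden at finite $d$, is due to Biskup and Chayes [BC]. They treated spin systems by means of the infrared bound [FSS]. A gauge theory raises three further problems.

1. The mean link vanishes by gauge invariance. We replace it by a conditional mean, using the random pinning of [M, JKR].
2. The infrared bound concerns observables linear in the field. We prove one for the plaquette. Its closest precursor is the bound for Polyakov loops in [BS].
3. The mean field is a matrix, and at large $N$ it could order gradually, one singular value after another. We exclude this using the structure of the generalized BGW model.

Section 2 deals with the one-link integral and Section 3 with the lattice theory. Section 4 lists what remains open.

## 2 Brezin–Gross–Witten model

We write $\operatorname{tr}=N^{-1}\operatorname{Tr}$ and $\|X\|^2=\operatorname{tr}XX^\dagger$. A contraction is a matrix of operator norm at most one. The letter $C$ stands for absolute constants.

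### 2.1 Mean-field functional

For $N\times N$ matrices $J$ and $m$ put
$$\mathcal F(J)=\frac{\log Z_G(J)}{N^2},\qquad \mathcal S(m)=\sup_J\big[\operatorname{Re}\operatorname{tr}J^\dagger m-\mathcal F(J)\big],\qquad u(m)=\operatorname{tr}(mm^\dagger)^2 .$$
The function $\mathcal S$ is non-negative and lower semicontinuous, and it is infinite unless $m$ is a contraction. By the Gibbs variational principle, a probability measure on $G$ with mean $m$ has relative entropy at least $N^2\mathcal S(m)$ with respect to the Haar measure.

The mean-field free energy is
$$\varphi(b)=\max_m\Big[\frac b4u(m)-\mathcal S(m)\Big]=\max_J\Big[\mathcal F(J)-\frac34b^{-1/3}\operatorname{tr}(J^\dagger J)^{2/3}\Big]\ge0.\tag{2.1}$$
The two maxima agree, because both equal the supremum of $\operatorname{Re}\operatorname{tr}J^\dagger m-\mathcal S(m)-\frac34b^{-1/3}\operatorname{tr}(J^\dagger J)^{2/3}$ over $(m,J)$. We also set
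$$D_b(m)=\varphi(b)-\frac b4u(m)+\mathcal S(m)\ge0,\qquad b_G=4\inf_{m\ne0}\frac{\mathcal S(m)}{u(m)}.$$
Thus $\varphi(b)>0$ exactly for $b>b_G$.

We say that $G$ has a *barrier* with constants $c,u_0>0$ if
$$\mathcal S(m)\ge\Big(\frac{b_G}4+c\Big)u(m)\quad\text{whenever } u(m)\le u_0.\tag{2.2}$$
Then the infimum defining $b_G$ is approached with $u(m)>u_0$, and therefore
$$\varphi(b)\ge\frac{u_0}4(b-b_G).\tag{2.3}$$

**Lemma 2.1.** *If $\int_GU\,dU=0$, then $0<b_G<\infty$ and $G$ has a barrier.*

*Proof.* The exponent in (1.1) is centred and bounded by $N^2\|J\|$. Hoeffding's lemma gives $\mathcal F(J)\le N^2\|J\|^2/2$. Hence
$$\mathcal S(m)\ge\frac{\|m\|^2}{2N^2}\ge\frac{\sqrt{u(m)}}{2N^{5/2}}.$$
So $b_G>0$, and $\mathcal S/u\to\infty$ as $u\to0$. The measure defined by (1.1) with $J=1$ has non-zero mean and finite entropy, so $b_G<\infty$. ∎

These constants depend on $G$. For the rest of Section 2, $G$ is $U(N)$ with $N\ge1$ or $SU(N)$ with $N\ge2$, and we remove this dependence.

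### 2.2 Log-gas representation of the generalized model

For $\nu\in\mathbb Z$ and $x_i\ge0$ let
$$Z_\nu(x)=\int_{U(N)}dU\,(\det U)^\nu\,e^{\sum_ix_i\operatorname{Re}U_{ii}} .$$
Clearly $Z_{-\nu}=Z_\nu$. It is known [SW] that
$$Z_\nu(x)=c_N\frac{\det_{i,j=1}^N\big(x_i^{j-1}I_{\nu+j-1}(x_i)\big)}{\Delta(x^2)},\qquad c_N=2^{N(N-1)/2}\prod_{j=1}^{N-1}j!,\tag{2.4}$$
where $\Delta$ is the Vandermonde determinant. Up to an elementary factor, this is the generalized BGW model of [MMS, A] at integer values of its parameter (see [BR]).

**Theorem 2.2.** *Let $\nu\ge0$ and $n=\lfloor N/2\rfloor$. Then*
$$Z_\nu(x)=2^nc_N\sum_{a_1<\dots<a_n}\Delta(a)^2\,a_1\cdots a_n\prod_{i=1}^N\frac{I_\nu(x_i)}{\prod_{k=1}^n(x_i^2+a_k)},\tag{2.5}$$
*where the $a_k$ run over the squares of the positive zeros of the Bessel function $J_\nu$.*

*Proof.* The series converges locally uniformly, so we may take the $x_i$ positive and distinct. Put $t=x^2$ and $\chi_k=x^kI_{\nu+k}(x)$. We have
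$$\chi_{k+1}=t\chi_{k-1}-2(\nu+k)\chi_k,$$
which is the Kac–Schwarz relation responsible for the KdV reduction in [A]. Therefore unitriangular column operations replace $\chi_{2k}$ by $t^k\chi_0$ and $\chi_{2k+1}$ by $t^k\chi_1$. The product formula for $I_\nu$ gives
$$\frac{\chi_1}{\chi_0}=\sum_a\frac{2t}{t+a}.$$

Take the factor $\chi_0(x_i)=I_\nu(x_i)$ out of each row. The columns are now $t^k$ for $0\le k<N-n$, and $\sum_a2t^k/(t+a)$ for $1\le k\le n$. Expand by multilinearity. Since $n\le N-n$, the polynomial columns allow us to replace $t^k/(t+a_k)$ by $(-a_k)^k/(t+a_k)$. The Cauchy–Vandermonde formula turns the determinant into
$$\pm2^n\Delta(t)\sum_{a_1,\dots,a_n}\frac{\Delta(a)\prod_ka_k^k}{\prod_{i,k}(t_i+a_k)},$$
with a sign depending only on $N$. Summation over the orderings of the $a_k$ gives (2.5) up to this sign. The sign is positive because $Z_0>0$. ∎

Put $F(\gamma)=\mathcal F(\gamma\cdot1)$.

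**Corollary 2.3.** *If $J$ has singular values $\gamma_1,\dots,\gamma_N$, then*
$$\mathcal F(J)\le\mathcal F(\operatorname{diag}(\gamma_1,\dots,\gamma_N))\le\frac1N\sum_iF(\gamma_i).\tag{2.6}$$
*The second inequality is strict unless all $\gamma_i$ coincide. Moreover, $\mathcal F(\operatorname{diag}(\gamma,\dots,\gamma,0,\dots,0))$ is a convex function of the number of entries $\gamma$.*

*Proof.* Let $x_i=N\gamma_i$. For $U(N)$ the first inequality is an equality. For $SU(N)$ write $J=e^{i\theta}V\operatorname{diag}(\gamma)W$ with $V,W\in SU(N)$. The Fourier series in $\theta$ is
$$Z_{SU(N)}(J)=\sum_{\nu\in\mathbb Z}e^{i\nu N\theta}Z_\nu(x).$$
Its coefficients are non-negative by (2.5), so it is largest at $\theta=0$.

For both groups, (2.5) gives a representation
$$Z_G(\operatorname{diag}\gamma)=\sum_\omega\prod_{i=1}^N\psi_\omega(x_i),\qquad\psi_\omega\ge0,$$
where $\omega=(\nu,a_1,\dots,a_n)$. The second inequality is now Hölder's inequality. Equality requires $\psi_\omega(x_i)/\psi_\omega(x_j)$ to be independent of $\omega$. Taking $\nu=0$ and varying $a_n$, we see that this forces $x_i=x_j$. Convexity follows from the Cauchy–Schwarz inequality. ∎

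Let $S(s)=\sup_{\gamma\ge0}[\gamma s-F(\gamma)]$. By (2.1) and (2.6), the mean-field problem is scalar:
$$\varphi(b)=\max_{\gamma\ge0}\Big[F(\gamma)-\frac34b^{-1/3}\gamma^{4/3}\Big]=\max_{0\le s\le1}\Big[\frac b4s^4-S(s)\Big].\tag{2.7}$$
In particular $b_G=4\min_{s>0}S(s)/s^4$. We call $s$ *optimal* for $b$ if it attains the last maximum. Comparing the two maxima, we obtain
$$S(s)=\gamma s-F(\gamma)\quad\text{for optimal } s\text{ and }\gamma=bs^3.\tag{2.8}$$

Let $s_1\ge\dots\ge s_N$ be the singular values of $m$. Testing $\mathcal S(m)$ with sources $J$ that have the same singular vectors as $m$, we get
$$D_b(m)\ge\frac1N\sum_i\Big[\varphi(b)-\frac b4s_i^4+S(s_i)\Big].\tag{2.9}$$
Every bracket is non-negative.

### 2.3 Sources of small rank

At $b=b_G$ the brackets in (2.9) vanish both at zero and at a positive value of $s_i$. So (2.9) gives no barrier for matrices of small rank. For these we use the Bessel equation, which is the quantum spectral curve of [A].

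**Lemma 2.4.** *Let $N\ge2$. If $J$ has singular values $\gamma_1,\dots,\gamma_N$, in any order, then*
$$\mathcal F(J)\le\frac1N\sum_{i=1}^N\ \sup_{0\le s<1}\Big[\gamma_is+\Big(1-\frac iN\Big)\log(1-s^2)\Big].\tag{2.10}$$
*Consequently, $\mathcal S(m)\ge1.8\,u(m)$ whenever $u(m)\le10^{-3}$.*

*Proof.* Let $z_k(x)$ be the average of $e^{x\operatorname{Re}v_1}$ over the unit sphere of $\mathbb C^k$. It satisfies $z_k''+(2k-1)z_k'/x=z_k$. The function $y=z_k'/z_k$ is increasing, so
$$0\le y'=1-y^2-\frac{(2k-1)y}x .$$
Thus $x\ge(2k-1)y/(1-y^2)$, and
$$\log z_k(x)=xy-\int_0^yx\,dy\le xy+\Big(k-\frac12\Big)\log(1-y^2).$$

By the singular value decomposition, $Z_G(J)$ is the average of $\exp(N\sum_i\gamma_i\operatorname{Re}U_{ii})$ over $U(N)$ or over a coset of $SU(N)$. Bound the last factor by $e^{N\gamma_N}$. For $i<N$, the $i$-th column, given the preceding ones, is uniform on the unit sphere of a subspace of dimension $N-i+1$. The projection of the $i$-th basis vector to this subspace has length at most one. Hence the conditional average of the $i$-th factor is at most $z_{N-i+1}(N\gamma_i)$. This proves (2.10).

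The Legendre transform of (2.10) is
$$\mathcal S(m)\ge-\frac1N\sum_{i<N}\Big(1-\frac iN\Big)\log(1-s_i^2).$$
We use $-\log(1-t)\ge\max(t,2t^2)$. A term with $i\le N/10$ is at least $1.8s_i^4$. For $i>N/10$ we have $s_i^4\le10u(m)\le10^{-2}$, so $s_i^2\ge10s_i^4$. On this range the weights $1-i/N$ decrease and have mean at least $1/4$. By Chebyshev's sum inequality, these terms add up to at least $2.5\sum_{i>N/10}s_i^4$. ∎

### 2.4 Large $N$ limit

The Gross–Witten formula, proved in [J], states that for $U(N)$ the function $F$ converges as $N\to\infty$ to
$$F_\infty(\gamma)=\begin{cases}\gamma^2/4,&0\le\gamma\le1,\\ \gamma-\frac34-\frac12\log\gamma,&\gamma\ge1.\end{cases}$$
The limit for $SU(N)$ is the same. Indeed, dividing the last column by $\det U$ maps the Haar measure of $U(N)$ to that of $SU(N)$, and changes $\operatorname{tr}U$ by at most $2/N$.

The functions $F$ are 1-Lipschitz, so $\varphi$ converges to the function $\varphi_\infty$ given by (2.7) with $F_\infty$ and
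$$S_\infty(s)=\begin{cases}s^2,&s\le1/2,\\ \frac14-\frac12\log(2-2s),&s\ge1/2.\end{cases}$$
The ratio $S_\infty'(s)/s^3$ decreases on $(0,3/4)$ and increases on $(3/4,1)$. Hence the only possible local maxima of $bs^4/4-S_\infty(s)$ are $0$ and the root $s(b)>3/4$ of
$$2bs^3(1-s)=1.$$
They have equal height when $s(b)$ is the root $s_*$ of (1.3), that is, at $b=b_\infty=6.42\ldots$. The optimal value is $0$ for $b<b_\infty$ and $s(b)$ for $b>b_\infty$. The proofs need only $b_\infty<7$, which follows from the trial value $s=7/8$.

**Proposition 2.5.** *The groups $U(N)$ and $SU(N)$ have barriers with constants independent of $N$, and $b_G\to b_\infty$ as $N\to\infty$.*

*Proof.* Since $\varphi\to\varphi_\infty$, we have $\limsup b_G\le b_\infty<7$. For large $N$, Lemma 2.4 then gives (2.2) with $c=0.05$ and $u_0=10^{-3}$. Lemma 2.1 covers the finitely many remaining groups. Finally, (2.3) at $b=b_\infty$ gives $\liminf b_G\ge b_\infty$. ∎

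**Proposition 2.6.** *Consider a sequence along which $b\to b_0>0$ and $D_b(m)\to0$, while either $G$ is fixed or $N\to\infty$. Along a subsequence, $N^{-1}\sum_i|s_i-s|\to0$, where $s$ is optimal for $b_0$ (with respect to $S_\infty$ in the second case).*

*Proof.* Let $G$ be fixed. A limit point $m$ has $D_{b_0}(m)=0$. By (2.9), all its singular values are optimal and $\mathcal S(m)=N^{-1}\sum_iS(s_i)$. Test $\mathcal S(m)$ with $\gamma_i=b_0s_i^3$. By (2.8), equality must hold in (2.6), so all $s_i$ coincide.

Let $N\to\infty$. From the definition of $S$, we have $\liminf S(\sigma_N)\ge S_\infty(\sigma)$ whenever $\sigma_N\to\sigma$. By (2.9), the distribution of the singular values therefore concentrates on the optimal values. This settles the case $b_0\ne b_\infty$.

For $b_0=b_\infty$ we must exclude a limit $(1-\alpha)\delta_0+\alpha\delta_{s_*}$ with $0<\alpha<1$. In that case $\mathcal S(m)\to\alpha S_\infty(s_*)$. Put $\gamma=b_\infty s_*^3$, and let $g(r)$ be the value of $\mathcal F$ at the diagonal matrix with $r$ entries $\gamma$ and $N-r$ zeros. Testing $\mathcal S(m)$ with a source of rank $\lfloor\alpha N\rfloor$ gives
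$$g(\lfloor\alpha N\rfloor)\ge\alpha\gamma s_*-\alpha S_\infty(s_*)-o(1)=\alpha F_\infty(\gamma)-o(1).$$
By Corollary 2.3, the function $\frac rNg(N)-g(r)$ is concave and vanishes at $r=0$ and $r=N$. It is $o(1)$ at $r=\lfloor\alpha N\rfloor$, so it is $o(1)$ for all $r$. Take $r=\lfloor N/10\rfloor$ and apply (2.10):
$$F_\infty(\gamma)\le\max_{s\ge0}\,[\gamma s-1.8s^4].$$
On the other hand, $S_\infty(s_*)=b_\infty s_*^4/4$ implies $F_\infty(\gamma)=\max_{s\ge0}[\gamma s-b_\infty s^4/4]$. This is a contradiction, because $b_\infty/4<1.8$. ∎

## 3 Lattice gauge theory

Now $G$ is again any closed subgroup of $U(N)$. We assume that $d$ exceeds a suitable absolute constant, and put
$$q=2(d-1),\qquad\delta=q^{-1/11},\qquad\varepsilon=d^{-1/23}.$$

We work on the torus $(\mathbb Z/L)^d$, where $L\ge4$ is a power of two. It has $dL^d$ links, each lying in $q$ plaquettes. Reversing a link replaces its matrix by the adjoint. Let $\mathcal Z_L$ be the integral of (1.2) with respect to the product Haar measure, and let $\langle\cdot\rangle$ be the corresponding expectation. Put
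$$f_L(b)=\frac{\log\mathcal Z_L}{N^2dL^d},\qquad f=\lim_{L\to\infty}f_L,\qquad w_\pm(b)=4f'(b\pm0).$$
Let $P_p=\operatorname{Re}\operatorname{tr}U_p$, and let $E$ be the average of $P_p$ over all plaquettes. The exponent in (1.2) equals $N^2dL^d\,bE/4$.

The following facts are standard [Ge]. The limit $f$ exists and is convex. If $w_-(b)=w_+(b)$, then $E$ converges in probability to this value. In general, the average plaquette of a translation-invariant Gibbs state lies in $[w_-(b),w_+(b)]$, and both ends are attained. A first-order transition is a point with $w_-(b)<w_+(b)$.

### 3.1 Infrared bound

For a site $x$ with $x_1=x_2=0$, let $P(x)$ be the variable $P_p$ of the plaquette spanned at $x$ by the unit vectors $e_1,e_2$.

**Lemma 3.1.** *Let $j\ge3$, and let $h$ be a real function on the sites with $x_1=x_2=x_j=0$. Then*
$$\Big\langle\Big(\sum_xh(x)\big(P(x+e_j)-P(x)\big)\Big)^2\Big\rangle\le\Big(1+\frac{2q}b\Big)^4\sum_xh(x)^2.$$

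*Proof.* The reflection $\theta:x_j\mapsto1-x_j$ exchanges two halves of the torus. The links joining the halves are pairwise disjoint, so we can gauge them to $1$. Write $|X|^2=\operatorname{Tr}XX^\dagger$. A plaquette joining the halves now has weight proportional to
$$e^{-\beta|U_l-U_{\theta l}|^2/2}=\mathrm{const}\int_{\mathbb C^{N\times N}}dY_l\;e^{-\beta|U_l-Y_l|^2-\beta|U_{\theta l}-Y_l|^2}.$$
We regard the $Y_l$ as additional random variables. The enlarged measure has two properties.

- Given $Y$, the two halves are independent, and $\theta$ exchanges their laws.
- Given $U$, the matrices $\xi_l=2Y_l-U_l-U_{\theta l}$ are independent centred Gaussians, with variance $1/\beta$ in each real coordinate.

Let $U^-$ and $U^+$ be the configurations in the layers $x_j=0$ and $x_j=1$. Extend $\Phi=\sum_xh(x)P(x)$ to arbitrary link matrices by the same formula, and set
$$B^\pm=\Phi(U^\pm)-\Phi(2Y-U^\pm)=\Phi(U^\pm)-\Phi(U^\mp+\xi).$$
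By the first property, $\langle B^+B^-\rangle\ge0$. Each $P(x)$ is real-linear in each of its four links, so the $\xi$-average of $\Phi(U^\mp+\xi)$ is $\Phi(U^\mp)$. Averaging over $\xi$ first, we obtain
$$\big\langle(\Phi(U^+)-\Phi(U^-))^2\big\rangle\le\big\langle\operatorname{Cov}_\xi\big(\Phi(U^-+\xi),\Phi(U^++\xi)\big)\big\rangle\le\sup_U\operatorname{Var}_\xi\Phi(U+\xi).$$

The plaquettes in $\Phi$ have no common links, so their variances add. The $\xi$-averages of $(U_l+\xi_l)(U_l+\xi_l)^\dagger$ and $(U_l+\xi_l)^\dagger(U_l+\xi_l)$ are both the scalar $1+2N/\beta=1+2q/b$. Since $|\operatorname{tr}X|\le\|X\|$, the variance of one plaquette is at most $(1+2q/b)^4$. ∎

The constant in Lemma 3.1 grows with $d$, but only polynomially. A short average is enough to overcome it. Let $n=\lceil10\log_2d\rceil$. Let $\bar P$ be the average of $P(x)$ over the cube $\{0,1\}^n$ in the directions $3,\dots,n+2$. Let $Q$ be its average over all $x$ with $x_1=x_2=0$.

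**Corollary 3.2.** *For $b\ge1/d$ we have $\langle(\bar P-Q)^2\rangle^{1/2}\le C/d$.*

*Proof.* Put $\kappa=(1+2q/b)^2\le25d^4$. By Lemma 3.1, passing from $\{0,1\}^k$ to $\{0,1\}^{k+1}$ changes the average by at most $\kappa2^{-k/2}$ in $L^2$. We continue until all $d-2$ directions are used.

Next, a unit shift changes the average over a $(d-2)$-dimensional cube of side $r$ by at most $\kappa r^{-(d-3)/2}$, since this holds for each of its layers. The cube of side $2r$ is a union of translates by at most $dr$ steps. So doubling the side costs at most $d\kappa r^{-(d-5)/2}$.

The sum over $k\ge n$ and $r=2,4,\dots,L/2$ is at most $C\kappa(d^{-5}+d\,2^{-d/2})\le C/d$. ∎

### 3.2 Mean links

We reveal the values of $U$ on a sparse random set of links $A$, chosen independently of $U$. From now on, $\langle\cdot\rangle$ includes the average over this choice. Let $\mathcal G$ be the $\sigma$-algebra generated by the choice and the revealed values. Put
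$$m_l=\langle U_l\mid\mathcal G\rangle,\qquad u_l=u(m_l),$$
and let $m_p$ be the product of the $m_l$ around $p$.

**Lemma 3.3.** *The random choice can be made invariant under all symmetries of the torus, in such a way that $\operatorname{Prob}(l\in A)\le\delta$ and*
$$\big\langle\,\big|\langle\operatorname{tr}U_p\mid\mathcal G\rangle-\operatorname{tr}m_p\big|\,\big\rangle\le8\delta.\tag{3.1}$$

*Proof.* Let $A_1,A_2,\dots$ be independent sets, each containing every link independently with probability $\delta^3$. Let $\mathcal G_k$ be generated by $A_1,\dots,A_k$ and the values of $U$ on them. The martingale $m_l^{(k)}=\langle U_l\mid\mathcal G_k\rangle$ has norm at most one. Hence for some $k$ with $0\le k<\lceil\delta^{-2}\rceil$,
$$\langle\|m_l^{(k+1)}-m_l^{(k)}\|^2\rangle\le\delta^2 .$$
By symmetry, the same $k$ serves all links. Take $\mathcal G=\mathcal G_k$ and $A=A_1\cup\dots\cup A_k$. Then $\operatorname{Prob}(l\in A)\le k\delta^3\le\delta$.

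Replace the four factors of $U_p$ by their conditional means, one at a time. Each step contributes a term $\operatorname{tr}(U_l-m_l)X_p$. Here $X_p$ is a product over the other three links of $p$, with a fixed pattern of factors $U$ and $m$.

Fix $l$ and the pattern, and let $p$ run over the $q$ plaquettes containing $l$. By symmetry, the number
$$\eta=\big\langle|\langle\operatorname{tr}(U_l-m_l)X_p\mid\mathcal G\rangle|\big\rangle$$
does not depend on $p$. With suitable $\mathcal G$-measurable phases $\zeta_p$, we thus have
$$\eta=\langle\operatorname{tr}(U_l-m_l)X\rangle,\qquad X=\frac1q\sum_p\zeta_pX_p.$$

Let $\iota_p$ be the indicator that the other three links of $p$ belong to $A_{k+1}$. These triples are disjoint. So the $\iota_p$ are independent of each other and of $(U,\mathcal G)$, and they have mean $\delta^9$. The matrix $\hat X=q^{-1}\delta^{-9}\sum_p\iota_p\zeta_pX_p$ is $\mathcal G_{k+1}$-measurable, and
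$$\langle\|X-\hat X\|^2\rangle\le q^{-1}\delta^{-9}=\delta^2.$$
Therefore
$$\eta=\langle\operatorname{tr}(U_l-m_l^{(k+1)})(X-\hat X)\rangle+\langle\operatorname{tr}(m_l^{(k+1)}-m_l^{(k)})X\rangle\le2\delta .$$
Adding the four steps gives (3.1). ∎

### 3.3 Free energy and average plaquette

**Theorem 3.4.** *For every closed $G\subset U(N)$ and every $b\ge1/d$,*
$$0\le f(b)-\varphi(b)\le Cb\,d^{-1/11}.$$
*Moreover, for each of the values $w=w_\pm(b)$ there is a contraction $m$ such that*
$$|w-u(m)|\le C\varepsilon,\qquad D_b(m)\le Cb\,\varepsilon.\tag{3.2}$$

*Proof.* **Lower bound.** Given $m$, put $J=b\,mm^\dagger m$. Orient all links from even to odd sites, and let them be independent, with the law defined by (1.1). If $m'$ is their mean, every $P_p$ has expectation $u(m')$. The variational principle gives
$$f_L\ge\frac b4u(m')-\operatorname{Re}\operatorname{tr}J^\dagger m'+\mathcal F(J).$$
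The function $bu/4$ is convex, and its gradient at $m$ is $J$. So the right-hand side does not increase when $m'$ is replaced by $m$, and it is at least $\frac b4u(m)-\mathcal S(m)$. Thus $f_L\ge\varphi$.

**Upper bound.** Let $H$ be the relative entropy of the lattice measure with respect to the product Haar measure, so that
$$f_L=\frac b4\langle E\rangle-\frac H{N^2dL^d}.\tag{3.3}$$
Condition on $\mathcal G$. By the chain rule and superadditivity, $H$ is at least the expected sum of the relative entropies of the conditional laws of the unrevealed links. Hence
$$H\ge N^2dL^d\,\langle\mathcal S(m_l);\,l\notin A\rangle.$$

Let $\bar u_p$ be the mean of $u_l$ over the four links of $p$. Combining the last inequality with (3.1) and (3.3), we find
$$f_L\le\varphi-\langle D_b(m_l);\,l\notin A\rangle-\frac b4\langle\bar u_p-\operatorname{Re}\operatorname{tr}m_p\rangle+Cb\delta.$$
Hölder's inequality for traces gives $|\operatorname{tr}m_p|\le\prod_{l\subset p}u_l^{1/4}$. By the inequality of arithmetic and geometric means, any two links $l,l'$ of $p$ satisfy
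$$\bar u_p-\operatorname{Re}\operatorname{tr}m_p\ge\tfrac14(\sqrt{u_l}-\sqrt{u_{l'}})^2\ge\tfrac1{16}(u_l-u_{l'})^2.$$
Both subtracted terms are therefore non-negative. Together with the lower bound, this yields
$$0\le f_L-\varphi\le Cb\delta,\qquad\langle D_b(m_l);\,l\notin A\rangle\le Cb\delta,\qquad\langle\bar u_p-\operatorname{Re}\operatorname{tr}m_p\rangle\le C\delta.\tag{3.4}$$
The first assertion follows. Using (3.1) once more, we also get, for $l,l'\subset p$,
$$\langle|u_l-u_{l'}|\rangle\le C\sqrt\delta,\qquad\big\langle|\langle P_p\mid\mathcal G\rangle-u_l|\big\rangle\le C\sqrt\delta.\tag{3.5}$$

**Long-range order.** Let $l$ join $0$ to $e_1$. For $x\in\{0,1\}^n$, the links $l$ and $l+x$ are connected by a chain of at most $n$ plaquettes. By (3.5) and Corollary 3.2,
$$\big\langle|\langle Q\mid\mathcal G\rangle-u_l|\big\rangle\le Cn\sqrt\delta+C/d\le C\varepsilon.$$
The variable $Q$ is unchanged by translations with $x_1=x_2=0$. Hence $\langle|u_l-u_{l+x}|\rangle\le C\varepsilon$ for all such $x$, however long. By symmetry, the same holds for links in the direction $e_3$ and translations with $x_3=x_4=0$.

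Every translation is a sum of two of these types, and two perpendicular links at a site share a plaquette. Therefore $\langle|u_l-u_{l'}|\rangle\le C\varepsilon$ for any two links of the torus. Inserting this in (3.5) and averaging over $p$, we obtain
$$\big\langle|\langle E\mid\mathcal G\rangle-u_l|\big\rangle\le C\varepsilon .$$

Suppose that $w_-(b)=w_+(b)=w$. Then $E\to w$ in probability, so $\langle|w-u_l|\rangle\le C\varepsilon$ for large $L$. The event $l\notin A$ has probability at least $1/2$. By (3.4) and Markov's inequality, some realization of $m_l$ on this event satisfies (3.2).

For general $b$, the numbers $w_\pm(b)$ are limits of values at points of differentiability. Since $D_b(m)$ is Lipschitz in $b$ uniformly in $m$, (3.2) holds for them as well. ∎

### 3.4 Phase transition

**Theorem 3.5.** *There are absolute constants $d_0$, $c_0>0$ and $C$ with the following property. Let $d\ge d_0$, and let $G$ be $U(N)$ with $N\ge1$ or $SU(N)$ with $N\ge2$. Then there is a point $b_t$ such that*
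$$|b_t-b_G|\le Cd^{-1/23},\qquad w_-(b_t)\le Cd^{-1/23},\qquad w_+(b_t)-w_-(b_t)\ge c_0 .$$
*In particular, the free energy is not differentiable at $b_t$, and there are at least two translation-invariant Gibbs states at this point.*

*The same holds for every closed $G\subset U(N)$ with $\int_GU\,dU=0$, with constants depending on $G$.*

*Proof.* Let $c,u_0$ be the constants of the barrier. Below, $C_1$, $C_2$ and the required size of $d$ depend only on $c$, $u_0$ and upper and lower bounds for $b_G$. For the unitary groups they are thus absolute, by Proposition 2.5. For the other groups we use Lemma 2.1.

Let $b_G/2\le b\le b_G+2c$ and $w=w_\pm(b)$. Theorem 3.4 provides $m$ with
$$|w-u(m)|+D_b(m)\le C_1\varepsilon\le u_0/4.$$

*Case $w\le u_0/2$.* Then $u(m)\le u_0$, and (2.2) gives $D_b(m)\ge\varphi(b)+cu(m)/2$. Together with (2.3), this yields
$$w\le C_2\varepsilon,\qquad b\le b_G+C_2\varepsilon.$$

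*Case $w>u_0/2$.* Then $u(m)>u_0/4$. Since $D_b(m)\ge(b_G-b)u(m)/4$, we get
$$b\ge b_G-C_2\varepsilon.$$

For large $d$, the first case therefore holds at the left end of the interval and the second at the right end. The function $w_+$ is non-decreasing. Put $b_t=\sup\{b:w_+(b)\le u_0/2\}$. Approaching $b_t$ from each side, we obtain
$$|b_t-b_G|\le C_2\varepsilon,\qquad w_-(b_t)\le C_2\varepsilon,\qquad w_+(b_t)\ge u_0/2.$$
So $c_0=u_0/4$ works for large $d$. ∎

The bounds do not depend on $N$, and $f$ is convex. Hence, for fixed $d\ge d_0$, every limit point of $f$ as $N\to\infty$ also has a discontinuous derivative.

Combining Theorems 3.4 and 3.5 with Propositions 2.5 and 2.6, we find the size of the jump.

**Corollary 3.6.** *Let $G$ be $U(N)$ or $SU(N)$, and let $d\to\infty$. If $G$ is fixed, every limit point of $w_+(b_t)-w_-(b_t)$ equals $s^4$, where $s>0$ minimizes $S(s)/s^4$. If also $N\to\infty$, at any rate, then*
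$$b_t\to b_\infty,\qquad w_+(b_t)-w_-(b_t)\to s_*^4 .$$

### 3.5 Master field

Fix $b\neq b_\infty$, $b>0$. Let $s$ be its optimal value at $N=\infty$, and put $\gamma=bs^3$. Attach to the links freely independent unitaries $X_l$ in an algebra with a trace $\tau$. For $b<b_\infty$ let them be Haar unitaries. For $b>b_\infty$ let them have the gapped Gross–Witten law
$$\frac\gamma\pi\cos\frac\theta2\,\sqrt{\frac1\gamma-\sin^2\frac\theta2}\;d\theta,\qquad\sin^2\frac\theta2\le\frac1\gamma .$$

**Theorem 3.7.** *Let $G$ be $U(N)$ or $SU(N)$, and let $\Gamma$ be a fixed closed lattice path. Let $N,d\to\infty$, with arbitrary $L$ exceeding the length $|\Gamma|$. Then $\operatorname{tr}U_\Gamma\to\tau(X_\Gamma)$ in probability. In particular, the limit is $s^{|\Gamma|}$ if $\Gamma$ uses no link twice.*

*Proof.* Let $\rho$ be the law defined by (1.1) with $J=\gamma\cdot1$. First suppose that the links are independent, with law $\rho$. Then for every $\eta>0$ there is $a>0$ such that, for large $N$,
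$$\operatorname{Prob}\big(|\operatorname{tr}U_\Gamma-\tau(X_\Gamma)|>\eta\big)\le e^{-aN^2}.\tag{3.6}$$
For $U(N)$ this combines three known facts. The eigenvalue distribution of each link converges to the law above, with deviations of probability $e^{-\mathrm{const}\cdot N^2}$ [HP]. Given the eigenvalues, the links are conjugated by independent Haar matrices, so they are asymptotically free [AGZ, §5.4]. The trace of a fixed word in them concentrates at the same speed $N^2$ [AGZ, §4.4]. For $SU(N)$ we correct the last column as in Section 2.4. This changes densities by a factor $e^{O(N)}$ and normalized traces by $O(1/N)$.

Now consider the lattice measure. By (3.4) and Proposition 2.6, there are $\mathcal G$-measurable $v_l\in G$ with $\langle\|m_l-sv_l\|^2\rangle\to0$. For $s=0$ take $v_l=1$. Otherwise take the unitary factor of $m_l$, multiplied by a phase $1+O(1/N)$ in the case of $SU(N)$. The last bound in (3.4) then gives $\langle\|v_p-1\|^2\rangle\to0$. Moreover, $\langle E\rangle\to s^4$, so (3.3) and (2.8) give
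$$\frac H{N^2dL^d}\to S_\infty(s)=\gamma s-F_\infty(\gamma).$$

Compare the conditional law of the unrevealed links with the product of the laws (1.1) with sources $\gamma v_l$. The expected relative entropy is at most
$$H-N^2\sum_l\big\langle\gamma\operatorname{Re}\operatorname{tr}v_l^\dagger m_l-F(\gamma);\,l\notin A\big\rangle=o(N^2dL^d).$$

Replace $\Gamma$ by its image under a uniformly random symmetry of the torus. This does not change the law of $\operatorname{tr}U_\Gamma$, and each link now lies on $\Gamma$ with probability at most $|\Gamma|/(dL^d)$. By Shearer's inequality, the marginal on the unrevealed links of $\Gamma$ has expected relative entropy $o(N^2)$. With probability $1-o(1)$, no link of $\Gamma$ is revealed.

The path $\Gamma$ lies in a box of fixed size and dimension, whose plaquettes satisfy $\|v_p-1\|\to0$ in probability. In an axial gauge for $v$, therefore, $\|v_l-1\|\to0$ along $\Gamma$. In this gauge, under the product law, $U_l=v_lU'_l$ with independent $U'_l$ of law $\rho$, and
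$$|\operatorname{tr}U_\Gamma-\operatorname{tr}U'_\Gamma|\le|\Gamma|\max_{l\subset\Gamma}\|v_l-1\|.$$
So (3.6) holds for the product law, with $2\eta$ in place of $\eta$, outside a $\mathcal G$-event of probability $o(1)$.

Finally, an event of reference probability $e^{-aN^2}$ has probability at most $(H'+\log2)/(aN^2)$ under a measure of relative entropy $H'$. Here $H'=o(N^2)$ on average, which completes the proof. ∎

## 4 Concluding remarks

We have shown that in high dimension the BGW model locates a first-order transition of Wilson's theory, uniformly in the rank of the group. Its deformation enters through the group $SU(N)$, whose one-link integral is the sum of the generalized BGW integrals over all integer values of the parameter.

Several questions are not settled here. We have not computed $d_0$. Our estimates would give a very large value, and they say nothing about $d=4$ or $d=5$. We do not exclude further, weaker singularities of the free energy at finite $d$. We also expect $b_t$ to be exactly the point where confinement is lost. Theorem 3.7 agrees with this, but it concerns loops of fixed size and does not prove it.
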